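\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\noi}{\noindent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\hvol}{\widehat{\vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
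\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Local volumes and Fano contractions]{Local volumes and singularities on the base \\ of a Fano contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noi The conjectures of McKernan and Shokurov, proved by Birkar, bound the log discrepancies on the base of a Fano contraction. We prove the corresponding statement for local volumes in all dimensions: if the local volumes of the total space are bounded below, then so are those of the base. The proof uses a relative cone and the canonical bundle formula, and gives a uniform Izumi inequality for the pullbacks of all functions on the base. As an application, the singularities produced from smooth $n$-folds by Fano--Mori contractions and flips have multiplicities, embedding dimensions, Cartier indices and local fundamental groups bounded in terms of $n$.
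\end{abstract}

\maketitle

\section{Introduction}

Each step of the minimal model program is built from a \emph{Fano contraction}, i.e.\ a projective morphism $f: X \to Y$ of normal varieties with $f_*\OO_X=\OO_Y$ for which $-K_X$ is $f$-ample. Even when $X$ is smooth, $Y$ is in general singular, and it is a basic problem to know which singularities occur. For extremal contractions of smooth threefolds, Mori \cite{M82} obtained a short list. In higher dimensions, classification results such as \cite{Ka89}, \cite{AW98} need restrictions on the dimension of $X$ or of the fibers.

In arbitrary dimension one asks for bounds in place of a list. Birkar \cite{B23} proved the conjectures of McKernan and Shokurov, according to which a lower bound for the log discrepancies of $X$ gives one for $Y$. Such a bound does not control the multiplicity, the Cartier indices or the local fundamental group of $Y$. An invariant that does control them is the \emph{local volume} $\hvol$ of C.~Li \cite{L18}, cf.\ \cite{XZ21}, \cite{XZ24}. The local volume form of the problem of McKernan and Shokurov is thus the following.

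\begin{question}\label{question}
Let $f:X\to Y$ be a Fano contraction of an $n$-fold that is smooth, or more generally has all local volumes at least $\ep>0$. Are the local volumes of $Y$ bounded below in terms of $n$ and $\ep$?
\end{question}

In this paper, we answer Question~\ref{question} affirmatively, for birational and fiber type contractions alike and without any condition on the Picard number.

\subsection{Statements of the main results} \hfill \\

\noi We work over $\CC$ and allow a boundary with arbitrary rational coefficients.

\begin{definition}\label{epsFano}
Let $(X,B)$ be a klt pair, $f:X\to Y$ a contraction with $\dim Y>0$, and $y\in Y$ a closed point. We call $f:(X,B)\to Y$ an \textbf{$\ep$-Fano contraction at $y$} if
\begin{itemize}
\item $\hvol(x,X,B)\ge \ep$ at every closed point $x\in f^{-1}(y)$, and
\item there is an $f$-ample $\QQ$-Cartier integral Weil divisor $L$ such that $-(K_X+B)-\ep L$ is $f$-nef.
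\end{itemize}
\end{definition}

If $-(K_X+B)$ is $f$-ample and $rB$ is integral, the second condition holds with $L=-r(K_X+B)$ for all $\ep\le 1/r$. In particular, a Fano contraction from a smooth variety to a positive-dimensional base is $1$-Fano at every point.

\begin{theorem}\label{main}
For every $n$ and $\ep>0$ there is $\delta=\delta(n,\ep)>0$ with the following property. Let $f:(X,B)\to Y$ be an $\ep$-Fano contraction at $y$ with $\dim X=n$. Then on a neighborhood of $y$ there is a klt pair $(Y,\Delta_Y)$ such that the following hold.
\begin{enumerate}
\item $\hvol(y,Y,\Delta_Y)\ge\delta$.
\item The multiplicity and the embedding dimension of $Y$ at $y$, the order of its regional fundamental group at $y$, and the Cartier index at $y$ of every $\QQ$-Cartier Weil divisor are at most $1/\delta$.
\item If $K_Y$ is $\QQ$-Cartier, then $\hvol(y,Y)\ge\delta$, and $(Y,(1+\delta)\Delta_Y)$ is lc at $y$.
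\end{enumerate}
\end{theorem}

The boundary $\Delta_Y$ comes from the canonical bundle formula. Some boundary is needed in (1), since $K_Y$ is never $\QQ$-Cartier for a flipping contraction with $B=0$.

We deduce Theorem~\ref{main} from our second main result. For $0\ne g\in \OO_{Y,y}$, let $\ord_y g$ be the largest $j$ with $g\in\fm_y^j$.

\begin{theorem}\label{izumi}
For every $n$ and $\ep>0$ there is $c=c(n,\ep)>0$ with the following property. Let $f:(X,B)\to Y$ be an $\ep$-Fano contraction at $y$ with $\dim X=n$. Then for \emph{every} nonzero $g\in\fm_y$, the pair
\[
\Bigl(X,\; B+\frac{c}{\ord_y g}\,\divisor (f^*g)\Bigr)
\]
is lc in a neighborhood of $f^{-1}(y)$.
\end{theorem}

Neither condition in Definition~\ref{epsFano} can be weakened to its qualitative or $\ep$-lc counterpart: see Examples~\ref{ex1} and \ref{ex2}. The constants $\delta$ and $c$ depend on the boundedness theorem of \cite{XZ24}, and we do not compute them.

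\subsection{Applications to the minimal model program} \hfill \\

\noi For flips and divisorial contractions we also have an explicit estimate, which does not use \cite{XZ24}.

\begin{theorem}\label{birational}
Let $(X,B)$ be a klt pair of dimension $n$ and $f:X\to Y$ a contraction such that $-q(K_X+B)$ is Cartier and $f$-very ample, for some integer $q\ge1$. Let $X\dashrightarrow X'$ be a birational contraction over $Y$ and $B'$ the pushforward of $B$. Assume that $K_{X'}+B'$ is $\QQ$-Cartier. Then $(X',B')$ is klt, and for every closed point $x'\in X'$ with image $y\in Y$,
\[
\hvol(x',X',B')\;\ge\;\frac{1}{(nq+1)^n}\,\inf_{x\in f^{-1}(y)}\hvol(x,X,B).
\]
\end{theorem}

\begin{corollary}\label{mmp}
Fix $n$ and $k$. Let $Z$ be obtained from a smooth quasi-projective $n$-fold by at most $k$ flips and divisorial contractions of a $K$-MMP, possibly followed by one arbitrary Fano contraction. Then the invariants of $Z$ listed in Theorem~\ref{main}~(2) are bounded in terms of $n$ and $k$. The local volumes of those $Z$ which are $\QQ$-Gorenstein lie in a finite set depending only on $n$ and $k$.
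\end{corollary}

We now compare these statements with the closest earlier work.

Han, Qi and Zhuang \cite{HQZ25} (cf.\ \cite{XZ26}) bound local volumes from below along an MMP. Their bound is independent of the number of steps, but it depends on global invariants of the initial variety. Our hypotheses are local over the base and place $X$ in no bounded family. They also cover the base of a fiber type or small contraction.

The theorem of \cite{B23} assumes only that the total space is $\ep$-lc, and concludes with a bound on log discrepancies. Under an $\ep$-lc assumption, the preprint \cite{O26} produces \emph{one} Cartier divisor through $y$ whose pullback has log canonical threshold bounded below, as conjectured by Birkar and Shokurov. Theorems~\ref{main} and \ref{izumi} have stronger hypotheses and stronger conclusions, and they use neither of these results.

Germs of Fano fibrations have also been studied through the weighted volume of Sun and Zhang \cite{SZ24}, see \cite{HMQWZ26} on stable degeneration and \cite{FFG26} on boundedness. The weighted volume is an invariant of the whole germ $X\to Y\ni y$, and we make no assumption on it. The comparison of sections on two birational models in our proof of Theorem~\ref{birational} is of the kind used in \cite{HQZ25} and \cite[Prop.~3.8]{FFG26}.

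\subsection{Outline of the proof of Theorems~\ref{main}, \ref{izumi}} \hfill \\

\noi The hypotheses supply many sections of an ample divisor on $X$, whereas the conclusions concern functions on $Y$. We place both in one local ring.

$\bullet$ \textbf{Relative cone.} For a suitable very ample $H$, let $W=\Spec\bigoplus_j H^0(X,jH)$. The key estimate, Proposition~\ref{cone}, bounds the local volume of $W$ at the vertex over $y$ from below. It tests each valuation against the jets at a single point of $X$, so that no information on the size of $f^{-1}(y)$ is needed.

$\bullet$ \textbf{Izumi inequality.} A singularity whose local volume is bounded below satisfies $\lct(g)\ge c/\ord g$ uniformly. As $Y$ is a retract of $W$, this gives Theorem~\ref{izumi}. We run this argument first for $B=0$, and use that case to remove the restriction on coefficients.

$\bullet$ \textbf{Discriminant.} The discriminant in the canonical bundle formula transfers the inequality from $X$ to every divisorial valuation over $Y$. This yields Theorem~\ref{main}.
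\\

Section 2 recalls local volumes and proves three estimates on a single klt germ. Section 3 treats the relative cone. Theorem~\ref{izumi} is proved in Section 4 and Theorem~\ref{main} in Section 5. Section 6 contains the applications and the examples.

\section{Local volumes and log canonical thresholds}

We follow \cite{KM98}, with these \textbf{conventions}.
\begin{itemize}
\item A \emph{pair} $(X,B)$ consists of a normal variety and an effective $\QQ$-divisor with $K_X+B$ $\QQ$-Cartier. We write $A_{X,B}(v)$ for the log discrepancy of a real valuation $v$.
\item A \emph{contraction} is a projective morphism of normal varieties with $f_*\OO_X=\OO_Y$. A \emph{birational contraction} over $Y$ is a birational map between normal varieties projective over $Y$ whose inverse contracts no divisor.
\item A \emph{klt germ} $x\in(X,B)$ is a klt pair with a closed point. The log canonical threshold at $x$ of an ideal or a function is denoted by $\lct_x(X,B;\,\cdot\,)$, or by $\lct(\,\cdot\,)$ when the germ is clear. If the closure of the center of $v$ contains $x$, then $\lct(\fa)\,v(\fa)\le A_{X,B}(v)$.
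\end{itemize}

\subsection{Local volumes} \hfill \\

\noi Let $x\in (X,B)$ be a klt germ of dimension $n$ with local ring $(R,\fm)$. For a valuation $v$ centered at $x$, put $\fa_\lambda(v)=\{g\in R: v(g)\ge\lambda\}$ and
\[
\vol(v)=\lim_{\lambda\to\infty}\frac{\ell(R/\fa_\lambda(v))}{\lambda^n/n!},\qquad
\hvol(x,X,B)=\inf_v A_{X,B}(v)^n\vol(v),
\]
where $\ell$ denotes length and $v$ runs over such valuations with $A_{X,B}(v)<\infty$. We use the following known facts.

\begin{enumerate}
\item[(V1)] $0<\hvol(x,X,B)\le n^n$, by \cite{L18} and \cite[Lem.~A.1]{LX19}.
\item[(V2)] $\hvol(x,X,B)=\inf\lct(\fa)^n e(\fa)$, over all $\fm$-primary ideals $\fa$, where $e$ is the multiplicity \cite[Thm.~27]{Liu18}. By taking a divisor that computes $\lct(\fa)$, one sees that divisorial valuations suffice in the definition of $\hvol$.
\item[(V3)] The order of the regional fundamental group of $X$ at $x$ (the local fundamental group of the smooth locus) and the Cartier index at $x$ of any $\QQ$-Cartier Weil divisor are at most $n^n/\hvol(x,X,B)$ \cite[Cor.~1.4]{XZ21}.
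\item[(V4)] (Stable degeneration, \cite{Bl18}, \cite{X20}, \cite{LX18}, \cite{XZ21}, \cite{XZ25}.) There is a unique valuation $u$ with $A_{X,B}(u)=1$ and $\vol(u)=\hvol(x,X,B)$, called the \emph{minimizer}. It is quasi-monomial and $\gr_uR$ is finitely generated. The induced degeneration $(X_0=\Spec\gr_uR,B_0;\xi)$ is a K-semistable log Fano cone with the same local volume. The valuation $\mathrm{wt}_\xi$ given by the grading has log discrepancy $1$.
\item[(V5)] (\cite[Thm.~1.1, 1.2]{XZ24}.) The K-semistable log Fano cones of dimension $n$, with coefficients in a fixed finite set and local volume at least $\ep$, are bounded. This means that they are fibers of finitely many finite type families of klt germs with a fiberwise good torus action, with $\xi$ in the Reeb cone of that torus. Moreover, the local volumes of $n$-dimensional klt germs with coefficients in a fixed finite set accumulate only at $0$.
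\end{enumerate}

We also need the summation formula $\JJ((\fa+\fb)^t)=\sum_{\lambda+\mu=t}\JJ(\fa^\lambda\fb^\mu)$ for multiplier ideals on $(X,B)$, see \cite{T06}, \cite{JM08}. For nonzero ideals $\fa,\fb\subset\fm$ and $t=\lct(\fa)+\lct(\fb)$, every summand lies in $\fm$. Hence
\begin{equation}\label{sum}
\lct(\fa+\fb)\le\lct(\fa)+\lct(\fb).
\end{equation}
A nonzero principal ideal in $\fm$ has threshold at most $1$, and $\fm$ has a reduction with $n$ generators. Therefore
\begin{equation}\label{maxideal}
\lct(\fm)\le n.
\end{equation}

\subsection{Sums of two graded sequences} \hfill \\

\noi A sequence of ideals $(\fa_k)_{k\ge1}$ is \emph{graded} if $\fa_k\fa_l\subset\fa_{k+l}$. The idea of applying \eqref{sum} to local volumes is from \cite{XZ21}.

\begin{lemma}\label{two}
Let $(\fa_k)$ and $(\fb_k)$ be graded sequences of nonzero ideals contained in $\fm$, with each $\fa_k+\fb_k$ being $\fm$-primary. Suppose that $\lct(\fa_k)\le\alpha/k$ and $\lct(\fb_k)\le\beta/k$ for all $k$. Then
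\[
\liminf_{k\to\infty}\frac{\ell\bigl(R/(\fa_k+\fb_k)\bigr)}{k^n/n!}\;\ge\;\frac{\hvol(x,X,B)}{(\alpha+\beta)^n}.
\]
\end{lemma}

\begin{proof}
Put $\fa_0=\fb_0=R$ and $\fc_k=\sum_{i=0}^k\fa_i\fb_{k-i}$. This is a graded sequence of $\fm$-primary ideals with $\fc_k\supset\fa_k+\fb_k$.

Fix $k$ and let $p=k!$. For $1\le i\le k$ we have $\fa_i^{p/i}\subset\fa_p$ and $\fb_i^{p/i}\subset\fb_p$. So every valuation $v$ that is nonnegative on $R$ satisfies $v(\fc_k)\ge\frac kp\, v(\fa_p+\fb_p)$. By \eqref{sum},
\[
\lct(\fc_k)\le\frac pk\lct(\fa_p+\fb_p)\le\frac{\alpha+\beta}{k}.
\]
Now (V2) gives $\hvol(x,X,B)\le(\alpha+\beta)^n e(\fc_k)/k^n$. The sequences $e(\fc_k)/k^n$ and $n!\,\ell(R/\fc_k)/k^n$ have the same limit \cite[Thm.~3.8]{LM09}, and $\ell(R/\fc_k)\le\ell(R/(\fa_k+\fb_k))$.
\end{proof}

The next inequality is due to Zhuang \cite{Z24}, up to the value of the constant. We include the short proof.

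\begin{lemma}\label{zhuang}
Let $u$ be a valuation centered at $x$ with $A_{X,B}(u)\le1$. For every nonzero $g\in\fm$,
\[
\lct(g)\cdot u(g)\cdot\vol(u)\;\ge\;\frac{\hvol(x,X,B)}{n2^n}.
\]
\end{lemma}

\begin{proof}
Let $t=\lct(g)$ and $b=u(g)$. Lemma~\ref{two} applies to $\fa_k=\fa_k(u)$ and $\fb_k=(g^{\lceil tk\rceil})$, with $\alpha=\beta=1$. Since $(\fa_k(u):g^j)=\fa_{k-jb}(u)$, we have
\[
\ell\bigl(R/(\fa_k+\fb_k)\bigr)=\ell(R/\fa_k(u))-\ell(R/\fa_{k-\lceil tk\rceil b}(u)).
\]
After division by $k^n/n!$, this tends to $\vol(u)\bigl(1-\max(1-tb,0)^n\bigr)$, which is at most $ntb\vol(u)$.
\end{proof}

\subsection{Izumi inequality with bounded denominators} \hfill \\

\noi The following consequence of \cite{XZ24} is the only non-explicit input in the proof of the main theorems.

\begin{proposition}\label{finite}
Given $n$, $q$ and $\ep>0$, there is $c_1>0$ such that
\[
\lct_x(X,B;g)\ge \frac{c_1}{\ord_x g}\qquad(0\neq g\in\fm)
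\]
for every $n$-dimensional klt germ with $qB$ integral and $\hvol(x,X,B)\ge\ep$.
\end{proposition}

\begin{proof}
Let $u$ and $(X_0,B_0;\xi)$ be as in (V4). Then $qB_0$ is integral, so this cone is a fiber of one of the finitely many families in (V5).

After stratifying the bases, we may assume that the coordinate ring of each family is generated over its base by finitely many torus eigenfunctions $z_i$ vanishing along the vertex section. Stratifying further, we may assume that each $z_i$ is zero on all fibers or on none, and that the boundary and the divisors of the nonzero $z_i$ admit a fiberwise log resolution. The thresholds of the nonzero $z_i$ at the vertices of the fibers then take finitely many positive values. Let $1/C$ be the smallest, so that $C$ depends only on $n,q,\ep$.

As $\mathrm{wt}_\xi$ has log discrepancy $1$, we get $\mathrm{wt}_\xi(z_i)\le C$. Thus $\gr_uR$ is generated by the initial forms of elements $h_i\in\fm$ with $0<u(h_i)\le C$. We claim that
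\begin{equation}\label{uord}
u(g)\le C\ord_x g .
\end{equation}
Suppose that $u(g)>Cj$. The initial form of $g$ is that of a linear combination of monomials in the $h_i$, each of value $u(g)$. Each such monomial has at least $j+1$ factors. So by subtracting an element of $\fm^{j+1}$ from $g$, we can increase its value. The value semigroup is finitely generated, so by repeating this we can make the value arbitrarily large. By Izumi's theorem for the single quasi-monomial valuation $u$ (\cite{ELS03}, cf.\ \cite{L18}), we have $\fa_\lambda(u)\subset\fm^{j+1}$ for $\lambda\gg0$. Hence $g\in\fm^{j+1}$, which proves \eqref{uord}.

Since $\vol(u)=\hvol(x,X,B)$, Lemma~\ref{zhuang} and \eqref{uord} give the assertion with $c_1=1/(n2^nC)$.
\end{proof}

\section{The relative cone}

\subsection{The setting} \hfill \\

\noi We first choose the polarization.

\begin{lemma}\label{veryample}
Given $n$ and $\ep>0$, there is an integer $N=N(n,\ep)\ge 2$ with the following property. Let $f:(X,B)\to Y$ be a contraction from an $n$-dimensional klt pair with $-(K_X+B)$ $f$-ample and $\hvol(x,X,B)\ge\ep$ along $f^{-1}(y)$. Let $L$ be an $f$-ample $\QQ$-Cartier integral Weil divisor. Then over some affine neighborhood of $y$, the divisor $H=NL$ is Cartier and very ample, and $\bigoplus_{j\ge0}H^0(X,jH)$ is generated in degree $1$ over $\OO(Y)$.
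\end{lemma}

\begin{proof}
By (V3), $\lfloor n^n/\ep\rfloor!\,L$ is Cartier along $f^{-1}(y)$, and hence over an affine neighborhood of $y$. We use the effective base point free theorem \cite{Ko93} in its relative form \cite[Thm.~2.2.4]{F09}: if $D$ is Cartier and $f$-nef and $D-(K_X+B)$ is $f$-ample, then a multiple of $D$ depending only on $n$ is $f$-generated. So a multiple $M$ of $L$, depending only on $n$ and $\ep$, is ample and globally generated.

Kawamata--Viehweg vanishing gives $H^i(X,jM)=0$ for $i>0$ and $j\ge0$. By Castelnuovo--Mumford regularity, $H^0(jM)\otimes H^0(M)\to H^0((j+1)M)$ is then surjective for $j\ge n$. We take $H=(n+1)M$.
\end{proof}

In the rest of this section, we fix the following data.
\begin{itemize}
\item $(X,B)$ is klt of dimension $n$, $f:X\to Y$ is a contraction onto an affine variety of positive dimension, and $y\in Y$ is a closed point.
\item $H$ is very ample and $S=\bigoplus_{j\ge 0}S_j$, with $S_j=H^0(X,jH)$, is generated in degree $1$ over $S_0=\OO(Y)$.
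\item $H\sim_\QQ-q(K_X+B)$ for an integer $q\ge1$.
\end{itemize}

Let $W=\Spec S$, and let $o\in W$ be the point with ideal $\fm_y\oplus S_{>0}$. Let $p:V=\Spec_X\bigoplus_{j\ge0}\OO_X(jH)\to X$ be the total space of $\OO_X(-H)$, with zero section $E\cong X$. We have the diagram
\[
\begin{CD}
V @>\mu>> W\\
@VpVV @VVV\\
X @>f>> Y.
\end{CD}
\]
Here $W$ is normal of dimension $n+1$. The morphism $\mu$ is projective and birational, and $\mu^{-1}(o)$ is the copy of $f^{-1}(y)$ in $E$. Put
\[
B_V=p^*B+\Bigl(1-\frac1q\Bigr)E,\qquad B_W=\mu_*B_V .
\]
Locally over $X$, the pair $(V,B_V)$ is the product of $(X,B)$ and $(\mathbb A^1,(1-\frac1q)[0])$, so it is klt. From $K_V+E\sim p^*K_X$ and $E\sim-p^*H$ we obtain $K_V+B_V\sim_\QQ0$. Hence $K_W+B_W\sim_\QQ 0$ and
\begin{equation}\label{crepant}
K_V+B_V=\mu^*(K_W+B_W).
\end{equation}
In particular $(W,B_W)$ is klt.

\subsection{Local volume of the cone} \hfill \\

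\noi The following estimate is the key result in the proof of the main theorems.

\begin{proposition}\label{cone}
If $\hvol(x,X,B)\ge\ep$ at every closed point of $f^{-1}(y)$, then
\[
\hvol(o,W,B_W)\;\ge\;\frac{\ep}{(n+1)^{n-1}(2q+1)^{n+1}} .
\]
\end{proposition}

\begin{proof}
Let $u$ be the minimizer of $o\in(W,B_W)$. By \eqref{crepant}, $A_{V,B_V}(u)=1$. By uniqueness, $u$ is invariant under the $\CC^*$-action given by the grading. So the ideals $I_\lambda=\{s\in S:u(s)\ge\lambda\}$ are homogeneous, and
\begin{equation}\label{graded}
\ell\bigl(\OO_{W,o}/\fa_\lambda(u)\bigr)=\sum_{j\ge0}\dim_\CC S_j/(S_j\cap I_\lambda).
\end{equation}

The center of $u$ on $V$ lies in $f^{-1}(y)\subset E$. Choose a closed point $x$ in its closure, and trivialize $H$ near $x$. Let $t$ be the corresponding fiber coordinate on $V$. A section $s\in S_j$ is then the function $\bar s\,t^j$, with $\bar s\in\OO_{X,x}$. Since $(V,B_V+\frac1qE)$ is lc, we have
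\begin{equation}\label{ut}
0\le u(t)\le q .
\end{equation}

Let $\fa_k=\{h\in\OO_{X,x}:u(p^*h)\ge k\}$. These ideals form a graded sequence and lie in $\fm_x$. They are nonzero, since they contain powers of $\fm_y$. If $(X,B+\fa_k^\lambda)$ is lc near $x$, then the product structure shows that $(V,B_V+(p^*\fa_k)^\lambda)$ is lc over a neighborhood of $x$, and hence $\lambda k\le1$. Thus $\lct_x(X,B;\fa_k)\le1/k$. By \eqref{maxideal} and Lemma~\ref{two}, the lengths $\ell_k=\ell(\OO_{X,x}/(\fa_k+\fm_x^k))$ satisfy
\begin{equation}\label{lk}
\liminf_{k\to\infty}\frac{\ell_k}{k^n/n!}\ge\frac{\ep}{(n+1)^n}.
\end{equation}

Now let $\lambda=(2q+1)k$ and $k\le j<2k$. As $H$ is very ample, the map $S_j\to\OO_{X,x}/\fm_x^k$, $s\mapsto\bar s$, is surjective. If $s\in S_j\cap I_\lambda$, then \eqref{ut} gives $u(\bar s)\ge\lambda-jq\ge k$, that is, $\bar s\in\fa_k$. So each of these $k$ values of $j$ contributes at least $\ell_k$ to \eqref{graded}. Therefore
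\[
\hvol(o,W,B_W)=\vol(u)\ge\liminf_{k\to\infty}\frac{(n+1)!\,k\,\ell_k}{((2q+1)k)^{n+1}},
\]
and \eqref{lk} completes the proof.
\end{proof}

\begin{lemma}\label{retract}
Let $g\in\fm_y$ be nonzero, viewed also as a function on $W$ near $o$. Then $\ord_og=\ord_yg$. If $0\le \tau\le\lct_o(W,B_W;g)$, then $(X,B+\tau\divisor (f^*g))$ is lc near $f^{-1}(y)$.
\end{lemma}

\begin{proof}
The maps $S_0\subset S\to S/S_{>0}=S_0$ induce local homomorphisms $\OO_{Y,y}\to\OO_{W,o}\to\OO_{Y,y}$ whose composition is the identity. This gives the first assertion.

By \eqref{crepant}, $(V,B_V+\tau\divisor (p^*f^*g))$ is lc along $\mu^{-1}(o)$. The same holds for the smaller boundary $p^*(B+\tau\divisor (f^*g))$. Since $p$ is smooth and maps $\mu^{-1}(o)$ onto $f^{-1}(y)$, the second assertion follows.
\end{proof}

\section{The uniform Izumi inequality}

We use general members of linear systems in the following way. If $(X,B)$ is klt and $G$ is a general member of a base point free system, then $(X,B+G)$ is lc. Hence for $0\le\theta\le\frac12$, the pair $(X,B+\theta G)$ is klt and
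\begin{equation}\label{half}
A_{X,B+\theta G}\ge\tfrac12A_{X,B}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem~\ref{izumi}}] We may assume that $\ep\le1$, and we shrink $Y$ around $y$ when needed.
\\

\emph{\textbf{Step 1}. The case $B=0$.} Apply Lemma~\ref{veryample} to the divisor $-K_X$. We obtain the setting of Section 3 with $H=-qK_X$ and $q=N(n,\ep)$. The divisor $qB_W$ is integral, and Proposition~\ref{cone} bounds $\hvol(o,W,B_W)$ from below in terms of $n$ and $\ep$. By Proposition~\ref{finite}, $\lct_o(W,B_W;g)\ge c_0/\ord_og$ for a constant $c_0=c_0(n,\ep)>0$. Lemma~\ref{retract} gives the theorem for $B=0$, with $c=c_0(n,\ep)$.
\\

\emph{\textbf{Step 2}. Germs with arbitrary coefficients.} We claim that every klt germ $z\in(Z,D)$ of dimension $d$ with $\hvol(z,Z,D)\ge\eta$, where $0<\eta\le1$, satisfies
\begin{equation}\label{anycoeff}
\lct_z(Z,D;g)\ge\frac{c_2(d,\eta)}{\ord_zg}\quad(0\ne g\in\fm_z),\qquad c_2(d,\eta)=\frac{\eta\,c_0(d,\eta)}{2^d\,d^{\,d+1}} .
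\end{equation}

Since $(Z,D)$ is klt, the algebra $\bigoplus_{j\ge0}\OO_Z(-jK_Z)$ is finitely generated \cite{BCHM}. Its Proj is a small birational contraction $h:Z_1\to Z$, possibly the identity, with $-K_{Z_1}$ $\QQ$-Cartier and $h$-ample. The strict transform $D_1$ of $D$ is effective and $\QQ$-Cartier, and $K_{Z_1}+D_1=h^*(K_Z+D)$.

Let $v$ be a valuation centered at a closed point $z_1\in h^{-1}(z)$. The map $\OO_{Z,z}/\fa_\lambda(v)\to\OO_{Z_1,z_1}/\fa_\lambda(v)$ is injective for all $\lambda$. Thus
\begin{equation}\label{compare}
A_{Z,D}(v)\le A_{Z_1}(v),\qquad \vol_Z(v)\le\vol_{Z_1}(v).
\end{equation}
It follows that $\hvol(z_1,Z_1)\ge\eta$ for all such $z_1$. So $h:(Z_1,0)\to Z$ is an $\eta$-Fano contraction at $z$, and Step 1 applies to it.

Fix $z_1$, and let $u$ be the minimizer of $z_1\in(Z_1,0)$. Since $A_{Z_1}(u)=1$, Step 1 gives $u(g)\le\ord_zg/c_0(d,\eta)$. By \eqref{compare} and (V1), we have $A_{Z,D}(u)\le1$ and $\vol_Z(u)\le d^d$. Lemma~\ref{zhuang}, applied to $u$ on the germ $z\in(Z,D)$, now gives \eqref{anycoeff}.
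\\

\emph{\textbf{Step 3}. The general case.} Let $L$ be as in Definition~\ref{epsFano}. Note that $-(K_X+B)$ is $f$-ample. Take $H=NL$ from Lemma~\ref{veryample} and put $q=\lfloor N/\ep\rfloor+1$. Then
\[
-(K_X+B)-\tfrac1qH=\bigl(-(K_X+B)-\ep L\bigr)+\bigl(\ep-\tfrac Nq\bigr)L
\]
is ample. So it is $\QQ$-linearly equivalent to $\theta G$, with $0<\theta\le\frac12$ and $G$ a general very ample divisor. Put $B^+=B+\theta G$. Then $H\sim_\QQ-q(K_X+B^+)$, and by \eqref{half} the local volumes of $(X,B^+)$ along $f^{-1}(y)$ are at least $\ep/2^n$.

Form the cone $(W,B^+_W)$ over $(X,B^+)$. Proposition~\ref{cone} gives $\hvol(o,W,B_W^+)\ge\eta$ for some $\eta=\eta(n,\ep)\in(0,1]$. By \eqref{anycoeff} and Lemma~\ref{retract}, the conclusion of the theorem holds for $(X,B^+)$ with $c=c_2(n+1,\eta)$. It then holds for $(X,B)$ as well.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{The discriminant} \hfill \\

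\noi Let $f:X\to Y$ be a contraction and $(X,\Delta)$ a klt pair with $K_X+\Delta\sim_\QQ0$. Let $P$ be a prime divisor on a birational model $Y'$ of $Y$. Take a model $X'$ of $X$ mapping to $Y'$, with the crepant pullback of $\Delta$. Let $t_P>0$ be the log canonical threshold of the pullback of $P$ to $X'$, taken over the generic point of $P$. It depends only on the valuation $\ord_P$. The \textbf{discriminant} on $Y'$ is $B_{Y'}=\sum_P(1-t_P)P$.

We use the canonical bundle formula in the following form (\cite[Thm.~2]{Ka98}, \cite[Thm.~0.2]{A04}). There is a projective resolution $\pi:Y'\to Y$ such that
\begin{itemize}
\item $A_{Y',B_{Y'}}(\ord_P)=t_P$ for every prime divisor $P$ over $Y$, and
\item the moduli part $M=-(K_{Y'}+B_{Y'})$ is $\pi$-nef.
\end{itemize}
Moreover $\pi_*B_{Y'}\ge0$, because $\Delta\ge0$.

\begin{lemma}\label{descend}
In this setting, let $Y$ be affine. There is a klt pair $(Y,\Delta_Y)$ with
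\[
\tfrac12t_P\le A_{Y,\Delta_Y}(\ord_P)\le t_P
\]
for all $P$ over $Y$. If $0\ne g\in\fm_y$ and $(X,\Delta+\tau\divisor (f^*g))$ is lc near $f^{-1}(y)$, then $\lct_y(Y,\Delta_Y;g)\ge \tau/2$.
\end{lemma}

\begin{proof}
The divisor $M$ is nef and big over $Y$, since $\pi$ is birational. By Kodaira's lemma, there is $F\ge0$ such that $M-\eta F$ is ample for all small rational $\eta>0$. Adding a general $\QQ$-divisor in this ample class to $\eta F$, we find $0\le M'\sim_\QQ M$ such that $(Y',B_{Y'}+2M')$ is sub-klt. Thus $0\le\ord_PM'<t_P/2$ for all $P$.

Put $\Delta_Y=\pi_*(B_{Y'}+M')\ge0$. Since $K_{Y'}+B_{Y'}+M'\sim_\QQ0$, this divisor is the pullback of $K_Y+\Delta_Y$. Hence $A_{Y,\Delta_Y}(\ord_P)=t_P-\ord_PM'$, which gives the first assertion.

For the second, the pair $(X,\Delta+\tau\divisor (f^*g))$ is lc over a neighborhood of $y$, as $f$ is proper. If the closure of the center of $P$ on $Y$ contains $y$, the definition of $t_P$ gives $\tau\ord_Pg\le t_P\le2A_{Y,\Delta_Y}(\ord_P)$.
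\end{proof}

\subsection{Local volumes on the base} \hfill

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Let $m=\dim Y$, and assume that $Y$ is affine. As $-(K_X+B)$ is ample, we can choose $\theta G\sim_\QQ-(K_X+B)$ as in \eqref{half}. Apply Lemma~\ref{descend} to $\Delta=B+\theta G$.

Let $c$ be the constant of Theorem~\ref{izumi} and put $\gamma=c/4$. By \eqref{half}, the conclusion of that theorem holds for $(X,\Delta)$ with $c/2$ in place of $c$. Hence
\begin{equation}\label{base}
\lct_y(Y,\Delta_Y;g)\ge\frac{\gamma}{\ord_yg}\qquad(0\ne g\in\fm_y).
\end{equation}

(1) Let $v$ be centered at $y$ with $A_{Y,\Delta_Y}(v)=1$. By \eqref{base}, $v(g)\le\ord_yg/\gamma$ for all $g$, so that $\fa_\lambda(v)\subset\fm_y^{\lceil\gamma\lambda\rceil}$. Therefore $\vol(v)\ge\gamma^m\mult_yY$, and
\begin{equation}\label{volmult}
\hvol(y,Y,\Delta_Y)\ge\gamma^m\mult_yY\ge\gamma^m .
\end{equation}

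(2) By \eqref{volmult} and (V1), $\mult_yY\le(m/\gamma)^m$. Since $(Y,\Delta_Y)$ is klt, $Y$ is Cohen--Macaulay. So its embedding dimension at $y$ is at most $\mult_yY+m-1$, by Abhyankar's inequality. The other two bounds follow from (V3).

(3) Suppose that $K_Y$ is $\QQ$-Cartier. Then $A_Y\ge A_{Y,\Delta_Y}$, so $\hvol(y,Y)\ge\gamma^m$. For the last assertion we may assume that $y$ lies in the support of $\Delta_Y$. Write $j\Delta_Y=\divisor(g)$ near $y$. Since $(Y,\Delta_Y)$ is klt, \eqref{maxideal} gives
\[
\frac1j<\lct_y(Y,0;g)\le\frac{m}{\ord_yg}.
\]
By \eqref{base}, $\lct_y(Y,\Delta_Y;g)\ge\gamma/(mj)$. Thus $(Y,(1+\frac\gamma m)\Delta_Y)$ is lc at $y$.

As $m\le n$, a single $\delta(n,\ep)$ serves for all three statements.
\end{proof}

\begin{remark}
When $K_Y$ is $\QQ$-Cartier, statement (3) and Lemma~\ref{descend} give
\[
t_P\ge\frac{\delta}{1+\delta}\,A_Y(\ord_P)
\]
for every $P$ whose center on $Y$ has $y$ in its closure. So the thresholds defining the discriminant are bounded below by a fixed proportion of the log discrepancies of $Y$.
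\end{remark}

\section{Applications to the minimal model program}

\subsection{Flips and divisorial contractions} \hfill

\begin{proof}[\textbf{Proof of Theorem~\ref{birational}}]
We may assume that $Y$ is affine. Let $H=-q(K_X+B)$, and let $H'=-q(K_{X'}+B')$ be its pushforward. Since the map is a birational contraction, each $s\in H^0(X,kH)$ defines a section $s'\in H^0(X',kH')$.

Let $v$ be a divisorial valuation, and put $A=A_{X,B}(v)$ and $A'=A_{X',B'}(v)$. Denote by $v(s)$ and $v(s')$ its values on the zero divisors of $s$ on $X$ and of $s'$ on $X'$. Comparing the pullbacks of $H$ and $H'$ on a common resolution, we get
\begin{equation}\label{shift}
v(s')=v(s)+kq\,(A'-A).
\end{equation}
A general $s$ has $v(s)=0$, while $v(s')\ge0$. Thus $A'\ge A>0$, and $(X',B')$ is klt.

Now let $v$ be centered at $x'$. Its center on $X$ lies in $f^{-1}(y)$; choose a closed point $x$ in the closure of this center. The ideals $\fa_k=\{h\in\OO_{X,x}:v(h)\ge kqA\}$ form a graded sequence with $\lct(\fa_k)\le1/(kq)$.

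For sufficiently divisible $k$, a trivialization of $kH'$ near $x'$ gives a linear map
\[
H^0(X,kH)\longrightarrow\OO_{X',x'}/\fa_{kqA'}(v).
\]
By \eqref{shift}, its kernel is $\{s:v(s)\ge kqA\}$. This is contained in the kernel of
\[
H^0(X,kH)\longrightarrow\OO_{X,x}/(\fa_k+\fm_x^k),
\]
and the latter map is surjective because $H$ is very ample. Hence
\[
\ell\bigl(\OO_{X',x'}/\fa_{kqA'}(v)\bigr)\ge\ell\bigl(\OO_{X,x}/(\fa_k+\fm_x^k)\bigr).
\]
Lemma~\ref{two} with $\alpha=1/q$ and $\beta=n$ yields
\[
(qA')^n\vol_{X'}(v)\ge\frac{\hvol(x,X,B)}{(n+1/q)^n}.
\]
We divide by $q^n$ and take the infimum over $v$, using (V2).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{mmp}}]
Let $X_0\dashrightarrow X_1\dashrightarrow\cdots$ be the given steps. All local volumes of $X_0$ equal $n^n$. Suppose that those of $X_i$ are at least $\ep_i$. By Lemma~\ref{veryample}, $-q_iK_{X_i}$ is very ample locally over the base of the next contraction, where $q_i=N(n,\ep_i)$. By Theorem~\ref{birational}, the local volumes of $X_{i+1}$ are at least
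\[
\ep_{i+1}=\frac{\ep_i}{(nq_i+1)^n}.
\]
Now apply Theorem~\ref{main} to the final Fano contraction, or to the identity map if there is none. (There is nothing to prove if $Z$ is a point.) The finiteness statement follows from Theorem~\ref{main}~(3), (V1) and (V5).
\end{proof}

The dependence on $k$ cannot be removed. For every $r$, the terminal threefold singularity $\frac1r(1,-1,1)$, of local volume $27/r$, is the output of a relative $K$-MMP starting from a resolution.

\subsection{Necessity of the hypotheses} \hfill

\begin{example}\label{ex1}
The second condition in Definition~\ref{epsFano} cannot be replaced by nefness, or even ampleness, of $-(K_X+B)$.

Let $f:X\to Y$ be the minimal resolution of the surface singularity $Y=\{ab=z^r\}$. Then $X$ is smooth and $-K_X$ is $f$-nef. However, $\hvol(y,Y,\Delta_Y)\le4/r$ at the origin for every klt boundary $\Delta_Y$. Also $\ord_ya=1$, while $\divisor(f^*a)$ has a component of multiplicity $r$.

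Now let $F$ be an effective exceptional divisor with $-F$ $f$-ample, and take $B=\eta F$ for a small rational $\eta>0$. Then $-(K_X+B)$ is $f$-ample and all local volumes of $(X,B)$ are at least $1$. Both theorems still fail for these pairs as $r\to\infty$.
\end{example}

\begin{example}\label{ex2}
The first condition cannot be replaced by a lower bound on log discrepancies.

Let the group $\mu_r$ of $r$-th roots of unity act on $\mathbb P^1\times\mathbb A^2$ by
\[
\zeta\cdot([z_0:z_1],a,b)=([z_0:\zeta z_1],\zeta a,\zeta^{-1}b).
\]
The quotient $X$ is a terminal threefold, and $X\to Y=\mathbb A^2/\mu_r$ is a Mori fiber space. Its base is the surface of Example~\ref{ex1}, of local volume $4/r$. The two singular points of $X$ have local volume $27/r$.
\end{example}

\end{document}
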